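# On ℓ₁ Regression over Turnstile Data Streams in Near-Optimal Space and Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Solving $\ell_1$ regression to within a factor $1+\epsilon$, for an $n\times d$ matrix whose entries are updated by a data stream, is a central problem in linear sketching. A sketch with $\tilde O(d\epsilon^{-2})$ rows is known to suffice, but the known way of extracting a solution from it takes time exponential in $d$. The known polynomial-time methods either use a number of rows superlinear in $d$ or lose at least a constant factor in the approximation.

We give a sketch with $\tilde O(d\epsilon^{-2})$ rows from which a $(1+\epsilon)$-approximate solution is obtained in polynomial time. It occupies $\tilde O(d^2\epsilon^{-2})$ bits and has polylogarithmic amortized update time. We also prove that $\Omega(d^2\epsilon^{-2})$ bits are necessary. The method extends to other convex Lipschitz losses, including the logistic loss.

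## 1 Introduction

In the turnstile model, a matrix $A\in\mathbb Z^{n\times d}$ is initially zero and receives $m$ records of the form $(j,c,v)$, where $|v|\le M$. Such a record adds $v$ to the entry $A_{jc}$. The rows of $A$ are denoted $a_1,\dots,a_n$. A linear sketch with $s$ rows stores $SA$ for a random $s\times n$ matrix $S$, and so consists of $sd$ counters. By *space* we mean the memory held while the stream is read.

In $\ell_1$ regression, the last column of $A$ holds the responses and
$$\mathrm{OPT}=\min\{\|Ax\|_1 : x_d=-1\}.$$
An *$\epsilon$-approximate solution* is a vector $x$ with $x_d=-1$ and $\|Ax\|_1\le(1+\epsilon)\mathrm{OPT}$. For $d=1$, the value OPT is the first frequency moment $F_1$. The notation $\tilde O$ hides factors polynomial in $\log(ndmM/\epsilon)$.

### 1.1 Review: Previous work on sketching for ℓ₁ regression

**Median estimators.** Indyk [11] estimates $F_1$ by the median magnitude of Cauchy sketches. With $\tilde O(d\epsilon^{-2})$ rows, this estimate of $\|Ax\|_1$ is accurate for all $x$ simultaneously (see [1]). It is not a convex function of $x$, and it is minimized by a search that is exponential in $d$. The sketch matrix is also dense.

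**Embeddings into $\ell_1$.** The function $\|SAx\|_1$ can be minimized by linear programming. Sohler and Woodruff [25] obtain distortion $O(d\log d)$ with $O(d\log d)$ rows, and Clarkson and Woodruff [6] obtain a constant-factor solution with a polynomial number of rows. Munteanu, Omlor and Woodruff [20] reduce this number to $\tilde O(d^{1+c})$ for any constant $c>0$. They reach $1+\epsilon$ with $(d\log n/\epsilon)^{O(1/\epsilon)}$ rows. Oblivious embeddings with constant two-sided distortion need exponentially many rows [26, 17].

**Row sampling.** When $A$ is stored, sampling $\tilde O(d\epsilon^{-2})$ rows by their Lewis weights preserves $\|Ax\|_1$ for all $x$ [2, 7]. A linear sketch can return only perturbed rows. Sohler and Woodruff [25] and, more recently, Munteanu and Omlor [19] sample perturbed rows with respect to a well-conditioned basis. This gives $\epsilon$-approximate solutions in polynomial time, with a number of sketch rows that is polynomial in $d/\epsilon$ but superlinear in $d$.

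**Other work.** For least squares, the turnstile space complexity is $\tilde\Theta(d^2/\epsilon)$ and is attained in polynomial time [5]. The related problem of preserving graph cuts under turnstile updates is treated in [18]. We know of no polynomial-time method for $\epsilon$-approximate $\ell_1$ regression with $\tilde O(d)$ sketch rows, even for fixed small $\epsilon$.

### 1.2 Contributions

We show that optimal space, up to logarithmic factors, is compatible with polynomial time. Our algorithm finds an $\epsilon$-approximate solution from a sketch with $\tilde O(d\epsilon^{-2})$ rows, using $\tilde O(d^2\epsilon^{-2})$ bits and $\tilde O(1)$ amortized time per update (Theorem 3.8). Every one-pass algorithm needs $\Omega(d^2\epsilon^{-2})$ bits (Theorem 4.1). We also obtain a $(1\pm\epsilon)$ subspace embedding into $\ell_1$ from $\tilde O(d\epsilon^{-3})$ sketch rows, and logistic regression from $\tilde O(\mu^2d\epsilon^{-2})$ rows, where $\mu$ is the complexity parameter of [21] (Corollary 3.9).

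The starting point is the $F_1$ estimator of Ganguly and Kar [9]; see also [23, 15]. They separate heavy items from light ones, and read each heavy item from a COUNTSKETCH [4] bucket in which no other heavy item lies. The reading is multiplied by the item's estimated sign, which makes the estimator linear in the bucket noise. The errors then cancel in the sum, and about $\epsilon^{-2}$ buckets suffice in place of $\epsilon^{-3}$.

We apply this idea to rows. The difficulty is that the sign of $a_j\cdot x$ depends on the unknown $x$. We take the signs from the *dual solution* of a linear program built on coarse readings. We then discard half of the heavy rows, retaining their signed linear terms, and read the other half twice as accurately. After $\log(1/\epsilon)$ such stages, a single convex program is accurate near the optimum.

Several other ingredients are borrowed. The treatment of light rows follows the subsampling of [12, 3], and the listing of heavy rows follows [8]. The covering argument is that of [2], and the gradual removal of a regularizer is from [16]. Retaining linear terms is a control variate in the spirit of [14], and trading sample size against accuracy is the principle of multilevel Monte Carlo [10].

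## 2 Algorithm for ℓ₁ regression

We solve a more general problem. After the stream ends, we are given three objects that are independent of the random bits of the structure below.

- A matrix $W$ of full column rank, with polynomially many rows, such that $N(x):=\|Wx\|_1\ge\|Ax\|_1$ for all $x$. Section 3.4 shows how to compute one.
- A convex, piecewise linear, 1-Lipschitz function $\phi$ with $\phi(0)=0$.
- A nonempty polytope $\mathcal X\subseteq\{x:N(x)\le R\}$, described by a linear program.

The goal is to minimize $F(x)=\sum_j\phi(a_j\cdot x)$ over $\mathcal X$ with additive error $O(\epsilon R)$. Replacing $x$ by $x/R$ and $\phi(z)$ by $\phi(Rz)/R$, we may assume that $R=1$.

By the Lewis weight algorithm of [7], one can compute in polynomial time a change of coordinates after which the nonzero rows $w$ of $W$ satisfy
$$\sum_w\|w\|\le 2d,\qquad \sum_w \frac{ww^T}{\|w\|}\succeq I. \tag{1}$$
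Here $\|\cdot\|$ is the Euclidean norm. We work in these coordinates. Since the sketch is linear, the change can be applied to it after the stream ends.

*Notation.* Assume $\epsilon\le1/100$. Let $\eta\in[\epsilon,1/100]$ be a parameter, equal to $1/100$ unless stated otherwise. Put
$$\ell=\lceil c_0\log_2(nd/\epsilon)\rceil,\qquad \kappa=c_1\ell^2,\qquad \theta=\epsilon^2/\kappa^6,\qquad L=\lceil\log_2(1/\epsilon)\rceil,$$
where $c_1$, and then $c_0$, are sufficiently large constants. Let $B_1$ be the least power of two that is at least $32d/\theta$. Let $k_0=4\ell(2\ell+1)B_1$, and let $B$ be the least power of two that is at least $12\ell k_0/\eta$. Thus $B=\tilde O(d\epsilon^{-2}\eta^{-1})$.

**ROWSKETCH structure.** We use independent random functions $c_1,\dots,c_{2\ell},c'_1,\dots,c'_L:[n]\to\{0,1\}$, called *coins*. A row *survives* a coin if the coin has value 1 on its index. For $0\le p\le2\ell$ and $0\le r\le i\le L$, let $P(p,r,i)$ be the set of rows that survive $c_1,\dots,c_p$ and $c'_{r+1},\dots,c'_i$. The *weight* of this set is $\omega=2^{p+i-r}$.

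For each such set $P$ we keep a structure with two groups of tables. Every table has its own hash function.

- There are $\ell$ *listing tables* with $B_1$ buckets each. For every bit position of the row index, a bucket holds two vectors: the sum of its rows from $P$ whose bit is 0, and the sum of those whose bit is 1.
- There are $\ell$ *reading tables* with $B$ buckets each. A bucket holds the sum of its rows from $P$.

All random functions are taken to be fully independent until Section 3.5.

### 2.1 Estimator

**Heavy and light rows.** In a structure of weight $\omega$, row $j$ is *heavy* if $\omega\|a_j\|>\theta$, and *light* otherwise. Each listing bucket spells out an index by choosing, in every bit position, the sum of larger norm. The *list* $H$ of the structure consists of those spelled indices that belong to $P$. Thus $|H|\le\ell B_1$.

To *read* a set $J\subseteq P$, find for each $j\in J$ a reading table in which no other row of $H\cup J$ shares the bucket of $j$. The reading $y_j$ is $\omega$ times the content of that bucket. Its error is $e_j=y_j-\omega a_j$.

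**Light estimator.** Light rows are subsampled until they are listed. Let $H_p$ be the list of $P(p,0,0)$, and let $K=\bigcup_pH_p$. For $j\in K$, let $p_j$ be the least $p$ with $j\in H_p$. The rows of $K$, with weights $2^{p_j}$, represent the whole matrix.

**Heavy estimator.** This estimator runs in stages $i=0,\dots,L$.

At stage 0, put $J_0=K$ and read each $j\in K$ from the structure $(p_j,0,0)$. Let $r_j$ be the least integer $r\ge0$ for which this reading has norm at most $2^r\kappa\theta$. Row $j$ is exempt from the coins $c'_1,\dots,c'_{r_j}$.

At stage $i$, the set $J_i$ consists of the rows $j\in K$ that survive $c'_{r_j+1},\dots,c'_i$. Row $j\in J_i$ is read from the structure $(p_j,\min(r_j,i),i)$, and all rows assigned to one structure are read together. We write $\omega_j$, $y_j$ and $e_j$ for its weight, reading and error at the current stage.

The estimator also maintains an affine function $\Lambda_i$, starting from $\Lambda_0=0$. Stage $i$ performs three steps.

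1. Find a minimizer $x_i$ over $\mathcal X$ of the convex function
$$G_i(x)=\Lambda_i(x)+\sum_{j\in J_i}\omega_j\,\phi(y_j\cdot x/\omega_j).$$
2. For each $j\in J_i$, find an affine function $\pi_j$ that lies below $\omega_j\phi(y_j\cdot x/\omega_j)$ and equals it at $x_i$, such that $x_i$ minimizes $\Lambda_i+\sum_{j\in J_i}\pi_j$ over $\mathcal X$. These functions are given by an optimal dual solution of the linear program in step 1. The gradient of $\pi_j$ is $\sigma_jy_j$ for some $\sigma_j\in[-1,1]$.
3. If $i<L$, let $D_i=\{j\in J_i:r_j\le i\}$. For $j\in D_i$, put $\xi_j=-1$ if $j$ survives $c'_{i+1}$, and $\xi_j=+1$ otherwise. Set
$$\Lambda_{i+1}=\Lambda_i+\sum_{j\in D_i}\xi_j\pi_j.$$

The output is the point $x_L$ together with the value $G_L(x_L)$. For $\phi(z)=|z|$ we have $\pi_j(x)=\sigma_j\,y_j\cdot x$, so $\sigma_j$ plays the part of the estimated sign in [9].

## 3 Analysis

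Below, $C$ denotes an absolute constant. An event holds *with high probability* (w.h.p.) if it fails with probability at most $2^{-\ell}\,\mathrm{poly}(nd\ell/\epsilon)$. We take union bounds over polynomially many such events without further comment.

We use Bernstein's inequality in its moment form. Let $r$ be even, and let the $X_j$ be $r$-wise independent with mean zero, $|X_j|\le b$ and $\sum_j\mathsf EX_j^2\le V$. Then
$$\Pr\Big[\Big|\sum_jX_j\Big|>C(\sqrt{rV}+rb)\Big]\le e^{-r}. \tag{2}$$

**Claim 1** *For all $x$, $\|x\|\le N(x)$. Moreover, $\sum_j\|a_j\|\le2d$.*

**Proof** See Appendix A.

The next lemma is our only tool for bounds that hold for all $x$ at once.

**Lemma 3.1** *Let $x^\circ\in\mathcal D\subseteq\{x:N(x)\le1\}$. Let $t_j:\mathcal D\to\mathbb R$ be at most $2^\ell$ functions such that*

*(a) $\sum_j|t_j(x)|\le\nu$ for all $x\in\mathcal D$;*

*(b) $|t_j(x^\circ)|\le\tau$;*

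*(c) $|t_j(x)-t_j(x')|\le|u_j\cdot(x-x')|+|u'_j\cdot(x-x')|$, for some vectors with $\|u_j\|+\|u'_j\|\le\tau$.*

*Let the $X_j$ be $Cd\ell$-wise independent with mean zero, $|X_j|\le1$ and $\mathsf EX_j^2\le q$. Then, w.h.p.,*
$$\sup_{x\in\mathcal D}\Big|\sum_jX_jt_j(x)\Big|\le\kappa\big(\sqrt{q\nu\tau}+\tau\big).$$

**Proof** See Appendix A.

**Lemma 3.2** *Consider a structure with row set $P$, weight $\omega$ and list $H$. The following hold w.h.p.*

*(i) For all $x$, the sum of $\omega|a_j\cdot x|$ over the light rows of $P$ is at most $2N(x)$.*

*(ii) $H$ contains every heavy row of $P$.*

*(iii) Let $J\subseteq P$, with $|J|\le B/8$, be chosen independently of the hash functions of the reading tables. Then $J$ can be read, $\|e_j\|\le\kappa\theta$ for all $j\in J$, and*
$$\sum_{j\in J}|e_j\cdot x|\le\ell\,\big(3|J|/B+2\kappa^2\theta\big)N(x)\quad\text{for all }x.$$

**Proof** (i) By homogeneity, it suffices to consider $N(x)\le1$. Apply Lemma 3.1 to all light rows of $A$, with $t_j(x)=\omega|a_j\cdot x|$, $X_j=\mathbf 1[j\in P]-1/\omega$ and $x^\circ=0$. Here $\nu=\omega$, $q=1/\omega$ and $\tau=\theta$. The sum in question has mean at most 1, and its deviation is at most $\kappa(\sqrt\theta+\theta)\le1$.

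(ii) Call $\omega\|a_j\|$ the *mass* of row $j$. By Claim 1, the expected number of heavy rows in $P$ is at most $2d/\theta$, and the expected light mass in $P$ is at most $2d$. By (2), these quantities are w.h.p. at most $4d/\theta$ and $4d$, respectively.

Fix a heavy row $j\in P$ and a listing table. Another heavy row shares the bucket of $j$ with probability at most $1/8$. The light mass in that bucket has mean at most $\theta/8$, so it exceeds $\theta/2$ with probability at most $1/4$. If neither event occurs, then in every bit position the sum containing $a_j$ has the larger norm, and the bucket spells $j$. All $\ell$ tables fail with probability at most $(3/8)^\ell$.

(iii) Since $|H\cup J|\le B/4$, a row of $J$ fails to be isolated in all tables with probability at most $4^{-\ell}$. Condition on the hash values of $H\cup J$. By (ii), all remaining rows of $P$ are light. The mass they place in any given bucket is a sum of independent terms, each at most $\theta$, with mean at most $4d/B\le\theta$. Hence (2) gives $\|e_j\|\le\kappa\theta$.

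Now fix a reading table, and let $q\le|J|/B$ be the fraction of its buckets that contain a row of $J$. Each remaining row falls into one of these buckets independently with probability $q$. Apply Lemma 3.1 to the centered indicators of these events, with $t_j(x)=\omega|a_j\cdot x|$, $\nu=2$ and $\tau=\theta$. For $N(x)\le1$, the sum of $\omega|a_j\cdot x|$ over the remaining rows in these buckets is at most
$$2q+\kappa(\sqrt{2q\theta}+\theta)\le3q+2\kappa^2\theta.$$
Each bucket is used for at most one reading. The triangle inequality and a sum over the $\ell$ tables complete the proof. ∎

### 3.1 Analysis of Light Estimator

Let
$$T_i(x)=\sum_{j\in J_i}\omega_j\phi(a_j\cdot x)$$
be the loss at stage $i$, computed from the true rows. In particular, $T_0(x)=\sum_{j\in K}2^{p_j}\phi(a_j\cdot x)$.

**Lemma 3.3** *W.h.p., $|T_0(x)-F(x)|\le\epsilon/(L+1)$ whenever $N(x)\le1$.*

**Proof** Let $U_p=P(p,0,0)\setminus(H_0\cup\dots\cup H_p)$, and define
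$$V_p(x)=\sum_{j\in K:\,p_j\le p}2^{p_j}\phi(a_j\cdot x)+2^p\sum_{j\in U_p}\phi(a_j\cdot x).$$
Then $V_0=F$. W.h.p. no row survives all $2\ell$ coins, in which case $V_{2\ell}=T_0$.

Passing from $V_p$ to $V_{p+1}$ doubles the weight of each row of $U_p$ that survives $c_{p+1}$ and deletes the others. Therefore
$$V_p(x)-V_{p+1}(x)=\sum_{j\in U_p}\pm\,2^p\phi(a_j\cdot x),$$
where the signs are given by $c_{p+1}$ and are independent of $U_p$.

By Lemma 3.2(ii), the rows of $U_p$ are light for the weight $2^p$. By Lemma 3.2(i) and the bound $|\phi(z)|\le|z|$, Lemma 3.1 applies with $\nu=2$, $\tau=\theta$, $q=1$ and $x^\circ=0$. Summing over $p$, the total error is at most
$$2\ell\kappa(\sqrt{2\theta}+\theta)\le4\ell\epsilon/\kappa^2\le\epsilon/(L+1).\qquad∎$$

### 3.2 Analysis of Heavy Estimator

We first show that the total reading error halves from one stage to the next.

**Lemma 3.4** *W.h.p., at every stage $i$, all readings succeed with $\|e_j\|\le\kappa\theta$, and*
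$$\sum_{j\in J_i}|e_j\cdot x|\le\eta\,2^{-i}N(x)\quad\text{for all }x. \tag{3}$$
*Moreover, every $j\in D_i$ satisfies $\|\omega_ja_j\|+\|y_j\|\le\tau_i:=5\cdot2^i\kappa\theta$.*

**Proof** We have $|K|\le k_0/4$, and $K$ does not depend on any reading table. So Lemma 3.2(iii) applies at stage 0. Put $s_j=2^{p_j}a_j$. The definition of $r_j$ and the bound $\|e_j\|\le\kappa\theta$ give
$$\|s_j\|\le2^{r_j+1}\kappa\theta,\qquad 2^{r_j}\le2+\frac{2\|s_j\|}{\kappa\theta}. \tag{4}$$
If $p_j\ge1$, then row $j$ was not listed at level $p_j-1$, so $\|s_j\|\le2\theta$. The rows with $p_j=0$ have total norm at most $2d$. Hence
$$\sum_{j\in K}2^{r_j}\le3|K|+\frac{4d}{\kappa\theta}\le k_0.$$

Condition on stage 0. Row $j$ lies in $J_i$ with probability $\min(1,2^{r_j-i})$, so $\mathsf E|J_i|\le2^{-i}k_0$. By (2), w.h.p. $|J_i|\le2^{1-i}k_0\le B/8$.

The set $J_i$ and its assignment to structures do not depend on the reading tables of stage $i$. There are at most $\kappa$ structures at this stage. Summing Lemma 3.2(iii) over them, the left side of (3) is at most $N(x)$ times
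$$3\ell\,2^{1-i}k_0/B+2\ell\kappa^3\theta\;\le\;\eta2^{-i-1}+\epsilon^2/4\;\le\;\eta2^{-i}.$$
The last step uses $\eta\ge\epsilon$ and $2^{-i}>\epsilon/2$.

Finally, let $j\in D_i$. Then $\omega_ja_j=2^{i-r_j}s_j$ has norm at most $2^{i+1}\kappa\theta$, by (4). The norm of $y_j$ is larger by at most $\kappa\theta$. ∎

By (3) and the Lipschitz property of $\phi$,
$$|G_i(x)-\Lambda_i(x)-T_i(x)|\le2^{-i}\quad\text{for all }x\in\mathcal X. \tag{5}$$

Let $F^*=\min_{\mathcal X}F$ and $\Delta(x)=F(x)-F^*$. Since $|F|\le N\le1$ on $\mathcal X$, we have $0\le\Delta\le2$. The next lemma is the main step. The error that it allows grows with $\Delta(x)$, but too slowly to move the minimizer.

**Lemma 3.5** *W.h.p., for all $0\le i\le L$ and all $x\in\mathcal X$,*
$$|\Lambda_i(x)+T_i(x)-F(x)|\le\frac{i+1}{L+1}\Big(\frac{\Delta(x)}2+\epsilon\Big). \tag{6}$$

**Proof** The case $i=0$ follows from Lemma 3.3. Suppose that (6) holds for some $i<L$. Condition on all random bits used up to and including stage $i$. These do not include the coin $c'_{i+1}$. Note that $2^{-i}>\epsilon$.

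*The linear terms are accurate near the optimum.* Define
$$\Phi(x)=\sum_{j\in J_i}\big[\omega_j\phi(y_j\cdot x/\omega_j)-\pi_j(x)\big].$$
Every term is nonnegative and vanishes at $x_i$. By step 2 of the estimator, the function $G_i-\Phi=\Lambda_i+\sum_j\pi_j$ is minimized over $\mathcal X$ at $x_i$. Hence $\Phi(x)\le G_i(x)-G_i(x_i)$ on $\mathcal X$.

By (5) and (6),
$$G_i(x)\le F^*+\tfrac32\Delta(x)+\epsilon+2^{-i},\qquad G_i(x_i)\ge F^*-\epsilon-2^{-i}.$$
Therefore
$$\Phi(x)\le\tfrac32\Delta(x)+4\cdot2^{-i}\le7. \tag{7}$$

*The change in the error is a sum with random signs.* For $j\in D_i$, put $t_j(x)=\omega_j\phi(a_j\cdot x)-\pi_j(x)$. A row of $D_i$ either is deleted or has its weight doubled, and the other rows of $J_i$ keep their weights. Thus
$$(\Lambda_i+T_i)-(\Lambda_{i+1}+T_{i+1})=\sum_{j\in D_i}\xi_jt_j. \tag{8}$$

We check the hypotheses of Lemma 3.1.

- By (3), $\sum_j|t_j(x)|\le\Phi(x)+2^{-i}$.
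- By Claim 1, $|t_j(x_i)|\le|e_j\cdot x_i|\le\kappa\theta\le\tau_i$.
- Condition (c) holds with $u_j=\omega_ja_j$, $u'_j=y_j$ and $\tau=\tau_i$, by Lemma 3.4.

For each $\rho\in\{2^{-i},2^{1-i},\dots,8\}$, apply Lemma 3.1 on $\mathcal D=\{x\in\mathcal X:\Phi(x)\le\rho\}$, with $x^\circ=x_i$, $\nu=2\rho$ and $q=1$.

Given $x\in\mathcal X$, take the least such $\rho$ with $\rho\ge\Phi(x)$. By (7), it exists and satisfies
$$\rho\le2\big(\Phi(x)+2^{-i}\big)\le3\Delta(x)+10\cdot2^{-i}.$$
So the absolute value of (8) at $x$ is at most
$$\kappa\Big(\sqrt{6\tau_i\Delta(x)}+\sqrt{20\cdot2^{-i}\tau_i}+\tau_i\Big).$$

By the inequality of arithmetic and geometric means,
$$\kappa\sqrt{6\tau_i\Delta(x)}\le\frac{\Delta(x)}{2(L+1)}+3(L+1)\kappa^2\tau_i.$$
We have $2^{-i}\tau_i=5\kappa\theta$ and $\tau_i\le5\kappa\theta/\epsilon$. Hence the terms that do not involve $\Delta(x)$ add up to at most
$$\frac{20(L+1)\kappa^3\theta}{\epsilon}+10\kappa^{3/2}\sqrt\theta=\Big(\frac{20(L+1)}{\kappa^3}+\frac{10}{\kappa^{3/2}}\Big)\epsilon\le\frac{\epsilon}{L+1}.$$
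This proves (6) for $i+1$. ∎

### 3.3 Total Error

We now combine the bounds at the last stage and restore the radius $R$.

**Theorem 3.6** *W.h.p., $F(x_L)\le F^*+8\epsilon R$ and $|G_L(x_L)-F^*|\le2\epsilon R$.*

**Proof** Take $R=1$. By (5), (6) and $2^{-L}\le\epsilon$, we have $|G_L(x)-F(x)|\le\Delta(x)/2+2\epsilon$ on $\mathcal X$. Let $x^*$ minimize $F$ over $\mathcal X$. Then
$$F^*+\Delta(x_L)/2-2\epsilon\le G_L(x_L)\le G_L(x^*)\le F^*+2\epsilon.$$
Both claims follow. ∎

### 3.4 Computing the Reference Norm

Let $Y$ be the matrix whose rows are the readings at stage 0. Lemma 3.3 with $\phi(z)=|z|$, together with (3), gives w.h.p.
$$\big|\,\|Yx\|_1-\|Ax\|_1\big|\le(\epsilon+\eta)N(x)\quad\text{for all }x. \tag{9}$$
We use this bound to improve a crude reference norm repeatedly.

We also maintain $Z=S_0A$, where $S_0$ is the sparse embedding of Nelson and Nguyen [22]. It has $z=\tilde O(d)$ rows and $\tilde O(1)$ nonzero entries per column, and it is generated by $\tilde O(1)$-wise independent hash functions. W.h.p.,
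$$\tfrac12\|Ax\|_2\le\|Zx\|_2\le2\|Ax\|_2\quad\text{for all }x.$$
In particular, $Z$ and $A$ have the same kernel. All losses depend on $x$ only through its projection on the row space of $Z$. Restricting to that space, we may assume that $A$ has full column rank.

**Lemma 3.7** *From $Z$ and $O(\ell)$ independent copies of the structure of Section 2, each with $\epsilon=\eta=1/100$ and the same $\ell$, one can compute in polynomial time a matrix $W$ with $\tilde O(d)$ rows such that, w.h.p.,*
$$\|Ax\|_1\le\|Wx\|_1\le4\|Ax\|_1\quad\text{for all }x.$$

**Proof** Comparing the $\ell_1$ and $\ell_2$ norms gives
$$\frac{\|Ax\|_1}{2\sqrt n}\le\|Zx\|_1\le2\sqrt z\,\|Ax\|_1.$$
Put $f_\gamma(x)=\|Ax\|_1+\gamma\|Zx\|_1$. For a decreasing sequence of powers of two $\gamma$, we construct a matrix $W_\gamma$ with $f_\gamma(x)\le\|W_\gamma x\|_1\le2f_\gamma(x)$.

Start with the least power of two $\gamma\ge2\sqrt n$, and take $W_\gamma=2\gamma Z$. Given $W_\gamma$, use it as the reference matrix for a fresh copy of the structure. By (9), the resulting matrix $Y$ satisfies
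$$\big|\,\|Yx\|_1-\|Ax\|_1\big|\le\tfrac{2}{50}f_\gamma(x)\le0.08\,f_{\gamma/2}(x).$$
Let $W_{\gamma/2}$ be $3/2$ times the matrix obtained by stacking $Y$ and $(\gamma/2)Z$. Then $\|W_{\gamma/2}x\|_1$ lies between $1.38f_{\gamma/2}(x)$ and $1.62f_{\gamma/2}(x)$, as required.

After $O(\ell)$ steps we have $\gamma\le1/(2\sqrt z)$, and then $\|Ax\|_1\le f_\gamma(x)\le2\|Ax\|_1$. ∎

### 3.5 Reducing Random Bits

It suffices that each coin and each hash function be $2B$-wise independent, with different functions independent of one another. Indeed, the analysis uses randomness within one function only through pairwise collision probabilities, inequality (2) with $r=O(\ell)$, and Lemma 3.1. In Lemma 3.2(iii), we first condition on at most $B/4$ values of a hash function. Its other values remain $B$-wise independent, and $B\ge Cd\ell$.

We therefore use random polynomials of degree less than $2B$ over $GF(2^\ell)$. There are $\tilde O(1)$ of them, and their coefficients take $\tilde O(B)$ bits.

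### 3.6 Space and Update time

There are $O(\ell^3)$ structures in each copy. Each holds $\tilde O(B)$ vectors of $d$ counters, and each counter has $O(\log(mM))$ bits. An update changes $\tilde O(1)$ counters. As in [15], we buffer $B$ updates and compute their hash values together by fast multipoint evaluation. This takes $\tilde O(1)$ amortized time per update.

After the stream ends, the algorithm performs $O(\ell)$ Lewis weight computations and solves $O(L)$ linear programs of polynomial size. The function $\Lambda_i$ enters only the objective of the program at stage $i$. If basic dual solutions are used, its bit length therefore grows by an additive polynomial per stage.

**Theorem 3.8** *There is a linear sketch with $\tilde O(d\epsilon^{-2})$ rows from which an $\epsilon$-approximate solution to $\ell_1$ regression can be computed in polynomial time, with probability at least $1-1/n$. It can be maintained over a turnstile stream in $\tilde O(d^2\epsilon^{-2})$ bits, including all random bits, with $\tilde O(1)$ amortized time per update.*

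**Proof** Compute $W$ by Lemma 3.7, and put $R=4\min\{N(x):x_d=-1\}$. Then $4\,\mathrm{OPT}\le R\le16\,\mathrm{OPT}$. If $R=0$, return a point attaining this minimum.

Otherwise, the set $\mathcal X=\{x:x_d=-1,\ N(x)\le R\}$ contains an optimal solution. Apply Theorem 3.6 to an independent copy of the structure, with $\phi(z)=|z|$. The error is at most $128\epsilon\,\mathrm{OPT}$, and we rescale $\epsilon$. The resource bounds were shown above. ∎

For logistic regression, the labels are absorbed into the rows, and one minimizes $\Psi(x)=\sum_j\ln(1+e^{a_j\cdot x})$. Following [21], let $\mu\ge1$ be a known number such that $\sum_j(a_j\cdot x)^-\le\mu\sum_j(a_j\cdot x)^+$ for all $x$.

**Corollary 3.9** *Each of the following can be computed in polynomial time, w.h.p., from a linear sketch with polylogarithmic amortized update time.*

*(a) A matrix $Y$ with $\tilde O(d\epsilon^{-2})$ rows such that $\|Yx\|_1\in(1\pm\epsilon)\|Ax\|_1$ for all $x$. The sketch has $\tilde O(d\epsilon^{-3})$ rows.*

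*(b) A point $x$ with $\Psi(x)\le(1+\epsilon)\min\Psi$. The sketch has $\tilde O(\mu^2d\epsilon^{-2})$ rows, where $\tilde O$ also hides logarithms of $\mu$.*

**Proof** See Appendix A.

## 4 Lower bound

We combine the column-selection argument of [5] with the reduction from indexing in [13].

**Theorem 4.1** *Let $d\ge3$, $\epsilon\le1/80$ and $n\ge Cd\epsilon^{-2}$. A one-pass turnstile algorithm that returns an $\epsilon$-approximate solution to $\ell_1$ regression with probability at least $9/10$ uses $\Omega(d^2\epsilon^{-2})$ bits. This holds even for entries of magnitude at most $n$.*

**Proof** Let $D=\lfloor(d-1)/2\rfloor$. Let $T$ be the largest odd integer at most $(80\epsilon)^{-2}$, and put $T'=320T$. Alice holds uniform signs $z_{c,g,t}$, for $c,g\in[D]$ and $t\in[T]$. Bob holds a uniform index $(c^*,g^*,t^*)$. A single message that lets Bob recover the indexed sign with probability $4/5$ must have $\Omega(D^2T)$ bits, even with public randomness.

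The players share uniform signs $r_{g,s,t}$, where $s\in[T']$. Define two matrices with $D$ columns and rows indexed by the pairs $(g,s)$:
$$V_{(g,s),c}=\operatorname{sgn}\sum_tz_{c,g,t}\,r_{g,s,t},\qquad U_{(g,s),g'}=\mathbf 1[g'=g]\,r_{g,s,t^*}.$$
Alice streams the entries of $-V$ and sends the state of the algorithm. Bob streams the entries of $U$ and $D$ further rows, so that the objective in the unknowns $u,v\in\mathbb R^D$ is
$$\|Uu-Vv\|_1+DT'\,\|v-\mathbf e_{c^*}\|_1.$$
Here $\mathbf e_{c^*}$ is a standard basis vector. Unused rows and columns are zero.

Each column of $V$ has $\ell_1$ norm $DT'$, so replacing $v$ by $\mathbf e_{c^*}$ does not increase the objective. The returned $u$ is therefore an $\epsilon$-approximate minimizer of
$$\sum_g\sum_s|u_g-\chi_{g,s}|,\qquad\text{where }\chi_{g,s}=r_{g,s,t^*}V_{(g,s),c^*}\in\{\pm1\}.$$
Put $X_g=\sum_s\chi_{g,s}$. The least possible cost of group $g$ is $T'-|X_g|$, while its cost is at least $T'$ if $u_gX_g\le0$. Hence
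$$\sum_{g:\,u_gX_g\le0}|X_g|\le\epsilon DT'. \tag{10}$$

Given the players' inputs, the variables $z_{c^*,g,t^*}\,\chi_{g,s}$ are independent. Their mean is the probability that $T-1$ uniform signs sum to zero, which is at least $1/(2\sqrt T)$. Call $g$ *good* if $z_{c^*,g,t^*}X_g\ge T'/(4\sqrt T)$. By Chebyshev's inequality, a given $g$ fails to be good with probability at most $16T/T'=1/20$.

By (10), at most $4\epsilon\sqrt T\,D\le D/20$ good groups have $\operatorname{sgn}u_g\ne z_{c^*,g,t^*}$. The stream does not depend on $g^*$. So Bob's answer $\operatorname{sgn}u_{g^*}$ is wrong with probability at most $1/10+1/20+1/20=1/5$. ∎

## 5 Conclusion

The one-pass turnstile space complexity of $\ell_1$ regression is $\tilde\Theta(d^2\epsilon^{-2})$ bits, and it is attained with polylogarithmic amortized update time and polynomial solution time. We have not optimized the logarithmic factors, and we do not claim that the dependence on $\mu$ in Corollary 3.9(b) is optimal. It remains open whether an explicit embedding as in Corollary 3.9(a) can be recovered in polynomial time from $\tilde O(d\epsilon^{-2})$ rows.

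## A Proofs

**Proof of Claim 1** By (1),
$$\|x\|^2\le\sum_w\frac{(w\cdot x)^2}{\|w\|}\le N(x)\max_w\frac{|w\cdot x|}{\|w\|}\le N(x)\|x\|. \tag{11}$$
For a standard Gaussian vector $g$, we have $\mathsf E|a\cdot g|=\sqrt{2/\pi}\,\|a\|$. Taking expectations in $\|Ag\|_1\le\|Wg\|_1$ gives $\sum_j\|a_j\|\le\sum_w\|w\|\le2d$. ∎

**Proof of Lemma 3.1** Normalize the nonzero vectors among the rows of $W$, the $u_j$ and the $u'_j$. Let $|x|_*$ be the largest absolute inner product of $x$ with one of these unit vectors. Then $|x|_*\le\|x\|\le N(x)$, and (11) gives $\|x\|^2\le|x|_*N(x)$. By (c), $|t_j(x)-t_j(x')|\le\tau|x-x'|_*$.

The dual Sudakov inequality [24] states that, for any norm $|\cdot|_*$, the Euclidean unit ball is covered by $\exp\big(C(\mathsf E|g|_*/\delta)^2\big)$ balls of $|\cdot|_*$-radius $\delta$. Here $\mathsf E|g|_*\le C\sqrt\ell$, since there are $O(2^\ell)$ unit vectors.

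We build nested partitions $\mathcal P_0=\{\mathcal D\},\mathcal P_1,\dots,\mathcal P_{\ell+1}$ of $\mathcal D$, in which the cells of $\mathcal P_s$ have $|\cdot|_*$-diameter at most $2^{1-s}$. Such a cell has Euclidean diameter at most $(2^{1-s}\cdot2)^{1/2}$. By the dual Sudakov inequality, it can be split into $\exp(C\ell2^s)$ cells of $|\cdot|_*$-diameter at most $2^{-s}$. By the usual volume argument, it can also be split into $9^d$ such cells. Using the better split at each step,
$$\ln|\mathcal P_{s+1}|\le C\ell\min(2^s,d).$$

Choose a representative in each cell, with $x^\circ$ representing $\mathcal D$. Let $x$ represent a cell of $\mathcal P_{s+1}$, and let $x'$ represent its parent. The differences $\delta_j=t_j(x)-t_j(x')$ satisfy $|\delta_j|\le\tau2^{1-s}$ and $\sum_j|\delta_j|\le2\nu$. So $\sum_jX_j\delta_j$ has variance at most $4q\nu\tau2^{-s}$.

Apply (2) with an even $r$ such that $\ln|\mathcal P_{s+1}|+2\ell\le r\le C\ell\min(2^s,d)$. Except with probability $e^{-2\ell}$, all cells of $\mathcal P_{s+1}$ satisfy
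$$\Big|\sum_jX_j\delta_j\Big|\le C\big(\sqrt{\ell q\nu\tau}+\ell\tau\big).$$
By (a), (b) and (2), the same bound holds for $|\sum_jX_jt_j(x^\circ)|$.

Within a cell of $\mathcal P_{\ell+1}$, the sum $\sum_jX_jt_j$ varies by at most $2^\ell\cdot\tau2^{-\ell}=\tau$. Adding these bounds along the chain from $x^\circ$ to any $x\in\mathcal D$ gives $C\ell^2(\sqrt{q\nu\tau}+\tau)$. This is the claimed bound once $c_1\ge C$. ∎

**Proof of Corollary 3.9** For (a), take $W$ from Lemma 3.7, put $\eta=\epsilon$ in (9), and rescale $\epsilon$. The matrix $Y$ has $|K|=\tilde O(d\epsilon^{-2})$ rows.

For (b), let $\Psi^*=\min\Psi$. The definition of $\mu$ gives $\|Ax\|_1\le(1+\mu)\Psi(x)$. It also shows that, for every $x$, some row has $a_j\cdot x\ge0$. Hence $\ln2\le\Psi^*\le n\ln2$.

Approximate $\ln(1+e^z)$ uniformly, to within $\epsilon/n$, by a convex, 1-Lipschitz, piecewise linear function $\psi$ with polynomially many pieces. Put $\phi=\psi-\psi(0)$. Then $F+n\psi(0)$ is everywhere within $\epsilon\le2\epsilon\Psi^*$ of $\Psi$.

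Take $W$ from Lemma 3.7, and use a structure with accuracy $\epsilon/(1+\mu)$. For each $s=0,\dots,\lceil\log_2n\rceil$, apply Theorem 3.6 on
$$\mathcal X_s=\{x:N(x)\le4(1+\mu)2^s\}.$$
Let $x^{(s)}$ and $v_s$ be the returned point and value. W.h.p., for every $s$,
$$F(x^{(s)})\le v_s+40\epsilon2^s\le\min_{\mathcal X_s}F+48\epsilon2^s.$$
Return the point $x^{(s)}$ for which the middle expression is smallest.

For the value of $s$ with $\Psi^*\le2^s<2\Psi^*$, the set $\mathcal X_s$ contains a minimizer of $\Psi$. The returned point therefore has loss at most $(1+O(\epsilon))\Psi^*$. Rescaling $\epsilon$ completes the proof. ∎
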